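\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Lemm}{Lemma}[section]
\newtheorem{Prop}[Lemm]{Proposition}
\newtheorem{Theo}{Theorem}
\theoremstyle{definition}
\newtheorem{Defi}[Lemm]{Definition}
\def\R{\mathbb R}\def\E{\mathbb E}\def\I{\mathcal I}\def\cS{\mathcal S}
\def\W{\mathcal W}\def\N{\mathcal N}\def\n{\mathbf n}\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\Per}{Per}

\begin{document}
\title{Flatness of interfaces for a Gibbs point process in dimension at most seven}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Gibbs measures of the area-interaction (Widom--Rowlinson) point process on its coexistence line at large activity, with no stationarity assumption. In dimensions $4$ to $7$ we prove that every extremal Gibbs measure is either one of the two pure phases, or consists of these two phases on the two sides of a hyperplane, up to a logarithmic error. This is an analogue, for particles at positive temperature, of Bernstein's theorem on minimal surfaces. It follows from a regularity estimate valid for all boundary conditions in dimensions $3$ to $7$: on a ball far from the boundary, the mean square distance from the interface to a hyperplane is bounded (logarithmic in the radius in dimension three). The proof combines Simons' theorem with an integration by parts formula expressing the Euclidean invariance of the energy.

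\bigskip
\noindent{\it Key words: DLR equations, phase coexistence, minimal surfaces, stress tensor.}
\end{abstract}

\section{Introduction}

A Gibbs point process is a solution of the DLR equations associated with an energy function. Ruelle \cite{Ru70} constructed solutions for superstable pair potentials, and Dereudre and Vasseur \cite{DV} obtained a stationary solution from stability and a decay condition. The next problem is to describe all the solutions. It is most delicate when two phases coexist. A boundary condition can then force an interface, and nothing in the DLR equations prescribes its shape in infinite volume.

We address this problem for the energy
\[
H(\omega)=z\,\Big|\bigcup_{x\in\omega}B(x,1)\Big|-\#\omega\,\log z ,
\]
introduced by Widom and Rowlinson \cite{WR}. It is stable but not superstable. For large $z$ it has a liquid phase and a gas phase \cite{Ru71,CCK}; see \cite{DH} for the phase diagram.

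In the plane, the Gibbs measures of this model are all stationary \cite{Ri}, and droplet boundaries have been analysed in detail \cite{HJKP}. Most other work concerns lattices. The Gibbs measures of the planar Ising model are mixtures of the two pure phases \cite{Ai,Hi}, and in every dimension the same holds for the stationary ones \cite{Bo}. From dimension three on there are states with a flat interface \cite{Do,BLPO}. Much has recently been learned about interfaces created by planar boundary conditions \cite{JL,LL,AGP}. These results do not constrain arbitrary Gibbs measures, whose classification is conjectural even for the three-dimensional Ising model at low temperature \cite{Co}.

For deterministic interfaces the corresponding question has a classical answer. An entire area-minimizing boundary in $\R^d$ is a hyperplane if $d\le7$ \cite{Si}, and need not be one if $d\ge8$ \cite{BDG}. Savin \cite{Sa} proved the same flatness for minimizers of the Allen--Cahn energy. We prove it for the Gibbs measures of $H$. Our main estimate holds for every boundary condition, and has the order of magnitude predicted by capillary wave theory \cite{BLS}.

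The proof has two parts. A Peierls argument shows that the interface minimizes area up to a factor close to one. With Simons' theorem this makes it nearly flat at every large scale, but allows its direction to drift from one scale to the next. To stop the drift we use the stress tensor. Its anisotropic part is carried by the boundary of the union of balls, and has the form of the first variation of area. We prove that, given the interface, the stress is in equilibrium up to a noise of surface order rather than volume order. The interface thus solves a noisy minimal surface equation, and its flatness improves from each scale to the next smaller one.

Several ideas are borrowed. The counting of colourings comes from \cite{CCK} and the exchange of two samples from \cite{vdB}. The stress tensor is that of Irving and Kirkwood \cite{IK}, and identities derived from translation invariance have long been used in the physics of interfaces \cite{We}. The iteration follows De Giorgi and Allard \cite{Al}, in the large-scale form familiar from stochastic homogenization \cite{AS}.

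Our result constrains the shape of Gibbs measures. It does not count those associated with a given hyperplane, and it requires $z$ to be large.

Section \ref{s2} contains the definitions and the two theorems, Section \ref{s3} some examples, and Section \ref{s4} the proofs.

\section{Notations and results}\label{s2}

Throughout, $3\le d\le7$ and $n=d-1$. We write $|\cdot|$ for the volume and $B(x,r)$ for closed balls.

\subsection{Finite volume measure}

We use the two-colour representation. A configuration $\omega=(\omega^+,\omega^-)$ is \emph{admissible} if points of opposite colours are at distance larger than $1$. Let $\Lambda$ be bounded and let $\xi$ be an admissible configuration outside $\Lambda$. Then $P^\xi_\Lambda$ is the law of two independent Poisson processes of intensity $z$ in $\Lambda$, conditioned to be admissible together with $\xi$. Integrating out $\omega^-$ produces the weight $e^{-H(\omega^+)}$. The Gibbs measures of the two models are in bijection \cite[Section 2]{DH}.

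Let $\Lambda=[-L,L]^d$ with $L$ an integer. The \emph{cells} are the closed cubes of the grid $m^{-1}\mathbb Z^d$. Their diameter $a=\sqrt d/m$ is at most $1/10$. A cell is \emph{void} if it contains no point, and \emph{occupied} otherwise. Two cells are \emph{linked} if their distance is at most $10$, and \emph{clusters} are the connected components for this relation. Regions of opposite colours are separated by a layer of void cells.

\begin{Defi}
The \textbf{interface} $V$ is the union of the clusters of void cells of $\Lambda$ that come within distance $10$ of $\Lambda^c$. Its \textbf{roughness} $A(x,R)$ in a ball is given by
\[
A(x,R)^2=\inf_{\Pi}\ \frac1{R^{n}}\int_{V\cap B(x,R)}\dist(y,\Pi)^2\,dy ,
\]
where $\Pi$ runs over affine hyperplanes.
\end{Defi}

Set $\Upsilon(R)=\log R$ if $d=3$, and $\Upsilon(R)=1$ if $d\geq4$.

\begin{Theo}\label{t1}
Let $3\le d\le 7$. There exist $m$ and $z_0$ such that, for each $z\ge z_0$, the following holds with a constant $C_z$. For every $L$, every boundary condition $\xi$, every $x\in\Lambda$ at distance $\ell$ from $\Lambda^c$ and every $2\le R\le\ell/4$,
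\[
\int A(x,R)^2\,dP^\xi_\Lambda\le C_z\Big(\Upsilon(R)+\frac{R^3}{\ell}\Big).
\]
\end{Theo}

\subsection{Infinite volume measure}

A Gibbs measure is a law whose conditional law in each bounded $\Lambda$, given the outside configuration $\xi$, is $P_\Lambda^\xi$. It is a mixture of extremal ones, and these are trivial on the tail $\sigma$-field. Filling $\Lambda^c$ with one colour and letting $L\to\infty$ gives the pure phases $\mu^+$ and $\mu^-$. They are the largest and the smallest Gibbs measures for the stochastic order \cite[Section 2]{DH}, so they are invariant under isometries. Let $\tau_x$ be the shift that brings $x$ to the origin.

\begin{Theo}\label{t2}
Let $4\le d\le7$ and $z\ge z_0$. For every extremal Gibbs measure $P$ other than $\mu^+$ and $\mu^-$, there is a unit vector $\nu$ such that, for every bounded local function $F$,
\[
P(F\circ\tau_x)\longrightarrow\mu^\pm(F)\qquad\text{as}\quad\frac{x\cdot\nu}{\log(2+|x|)}\to\pm\infty .
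\]
\end{Theo}

\section{Examples}\label{s3}

\paragraph{Planar boundary conditions.} Put dense $+$ points above a hyperplane and dense $-$ points below it, so that the interface crosses the box. For $4\le d\le7$, Theorem \ref{t1} says that it stays within bounded mean square distance of a hyperplane on each ball of radius $L^{1/3}$ in the central half of the box.

\paragraph{Corners, slabs and necks.} The $-$ points may instead fill a wedge, a slab or one side of a catenoid. The estimate is the same. By Theorem \ref{t2}, every local limit is a mixture of pure phases and of states with a single flat interface.

\paragraph{Higher dimension.} The assumption $d\le7$ is used only once, through Simons' theorem in Proposition \ref{good}. In $\R^8$ the Simons cone is area-minimizing \cite{BDG}. We do not know whether it corresponds to a Gibbs measure.

\section{Proof of the theorems}\label{s4}

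Constants $C,c$ depend only on $d$. Constants $C_a$ may also depend on the cells, and $C_z$ on all the fixed parameters. These parameters are chosen in the following order: a small $\theta>0$, then $\eta=\theta^{n+4}$ and $\eps=\eta^2$, then $m$, then $z$. Until Section \ref{last}, $\E$ is the expectation under $P_\Lambda^\xi$.

\subsection{Geometry of the interface}

Put $V^*=V\cup\Lambda^c$ and $\varrho(x)=\dist(x,V^*)$. An occupied cell has a single colour, and touching occupied cells have the same colour.

A \emph{bubble} is a connected component of the union of the void cells not in $V$. Its \emph{hull} is the complement of the unbounded component of its complement. Bubbles are at distance larger than $10$ from $V^*$. So are hulls, since $V^*$ is unbounded and linked. Hulls are nested or disjoint. The cells that lie outside a hull and touch it are occupied, and they form a connected set \cite[Lemma 2.1]{DP}. A path of touching cells not in $V$ can therefore be diverted round the maximal hulls. Hence, in each connected component of the union of the cells not in $V$, the cells outside the hulls share one colour. We call it the \emph{phase} $\chi$ of the component. It has three properties.
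\begin{itemize}
\item[(P1)] A cell not in $V$ and within distance $10$ of $V^*$ is occupied, with colour $\chi$.
\item[(P2)] A cell not in $V$ that contains no point of colour $\chi$ lies in a hull.
\item[(P3)] Two points of $\omega$ in $\Lambda$ at distance at most $1$ have the same phase. (If the segment joining them meets $V$, use (P1).)
\end{itemize}

Let $\mathrm d(y)=\dist(y,\omega^+)$. It is at most $a$ on cells of colour $+$, and at least $1-a$ on cells of colour $-$. Define
\[
u=\min\Big(1,\frac{(\mathrm d-a)_+}{1-2a}\Big)\text{ on }V,\qquad u=0\text{ in phase }+,\qquad u=1\text{ in phase }-.
\]
By (P1), $u$ is Lipschitz and $(1-2a)|\nabla u|\le\mathbf 1_V$. In particular:
\begin{equation}\label{cross}
\text{a segment joining the two phases meets $V$ in length at least $1/2$.}
\end{equation}

Let $U=\{\mathrm d\le1\}$, and let $\n$ be the inner unit normal of $\partial U$. For $y\in\partial U$ and $\frac14\le s\le\frac12$, the point $y+s\n$ lies in a void cell, and $\nabla\mathrm d=-\n$ there. So, away from $\partial\Lambda$, a point of $\partial U$ is either within distance $1/2$ of $V$ or at distance larger than $9$. Let $\cS$ be the first part. It is the boundary, with outer normal $\n$, of the set $E$ that coincides with $U^c$ within distance $2$ of $V$ and with the phase $-$ elsewhere.

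The map $(y,s)\mapsto y+s\n$ is injective for $s<1$, with Jacobian $(1-s)^n$. Thus $\partial U$ has area at most $C$ in each unit ball. Moreover, for a unit vector $\nu$ and a set $O$ with $1$-neighbourhood $O'$,
\begin{equation}\label{ray}
\int_{\cS\cap O}1\le C|V\cap O'|,\qquad
\int_{\cS\cap O}|\n-\nu|^2\le C\int_{O'}\big(\mathbf 1_V+(1-2a)\partial_\nu u\big).
\end{equation}
Indeed the last integrand is nonnegative, and equals $|\n-\nu|^2/2$ at the points $y+s\n$ above.

\subsection{Almost minimality and good balls}

\begin{Lemm}\label{surgery}
Let $\Delta$ be a finite union of cells, and let $X,W\subset\Delta$ be unions of cells with no cell in common. Let $\mathcal E$ be an event on which $X$ is void and on which, after deleting the points in $W$ and adding any finite set of points in $X$, the points in $\Delta$ can be recoloured admissibly. Then, for every boundary condition,
\[
P^\xi_\Delta(\mathcal E)\le\exp\big(z|W|-z|X|+C_a|X\cup W|\big).
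\]
\end{Lemm}
\begin{proof}
Forget the colours. The density with respect to the Poisson process of intensity $z$ is proportional to the number of admissible colourings. This number is $0$ or $2^k$, where $k$ counts the components (for distances at most $1$) not attached to $\xi$. A cell meets at most one component, so changing the points in $X\cup W$ changes $k$ by at most $C_a|X\cup W|$. Fix the points outside $X\cup W$. Compare the configurations in which $X$ is void, of Poisson mass $e^{-z|X|}$, with those in which $W$ is void. The latter have mass $e^{-z|W|}$ and are all colourable.
\end{proof}

Let $B(x,r)\subset\Lambda$ and $\rho\le r-2$. Let $S$ be the union of the cells meeting $\{\rho\le|y-x|\le\rho+1\}$, and $O$ the union of the other cells contained in $B(x,\rho)$. A \emph{competitor} consists of a union of cells $W_0\subset O\cup S$ and a sign function $\chi'$ on $(O\cup S)\setminus W_0$ that takes equal values at points at distance at most $1$. Let $W_1$ be the union of the cells of $S$, not in $V\cup W_0$, on which $\chi'\neq\chi$.

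We call $B(x,r)$ \emph{$\delta$-tame} if
\begin{equation}\label{tame}
|V\cap O|\le|W_0|+|W_1|+\delta|Z|
\end{equation}
for every $\rho$, every competitor, and every union of cells $Z\subset B(x,r)$ that contains $(V\cap O)\cup W_0\cup W_1$ and whose clusters have diameter at least $\sqrt r$.

\begin{Lemm}\label{tamelemma}
For $z\ge z_0(a,\delta)$, the ball $B(x,r)$ is $\delta$-tame with probability at least $1-C_ar^de^{-\sqrt r}$. This also holds conditionally on the configuration outside any union of cells containing the ball.
\end{Lemm}
\begin{proof}
Take $X=(V\cap O)\setminus W_0$ and $W=(W_0\setminus V)\cup W_1$. Delete the points in $W$. Multiply the colour of each remaining point of $O\cup S$ by $\chi\chi'$, and give the colour $\chi'$ to points added in $X$. Colours in $S$ do not change, and (P1) and (P3) show that the result is admissible.

If \eqref{tame} fails, then $|X|-|W|>\delta|Z|$. By Lemma \ref{surgery}, a given triple $(Z,X,W)$ occurs in this way with probability at most $e^{-(z\delta-C_a)|Z|}$. There are at most $e^{C_a|Z|}$ pairs $(X,W)$ for each $Z$. There are at most $C_a^k$ clusters of $k$ cells through a given cell, and each cluster of $Z$ has at least $c\sqrt r$ cells. Summing over nonempty $Z$ gives the bound.
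\end{proof}

Take $W_0=\emptyset$, $\chi'=+$ and $Z=(V\cap O)\cup S$, which is a single cluster. In a tame ball with $\delta\le1/2$ and $r\geq10$ we get $|V\cap B(x,r/2)|\le Cr^n$. Consequently
\begin{equation}\label{area}
\E|V\cap B(x,R)|\le C_aR^n\qquad\text{if }B(x,3R)\subset\Lambda .
\end{equation}

\begin{Defi}
For $q\in V$, the ball $B(q,r)$ is \textbf{good} if $r\ge\eps^{-2}$ and there is a unit vector $\nu$ such that:
\begin{itemize}
\item[-] the points $y$ of the ball with $\pm(y-q)\cdot\nu>\eps r$ are outside $V$ and have phase $\pm$;
\item[-] $|V\cap B(q,r)|\le20r^n$ and $\int_{\cS\cap B(q,r)}|\n-\nu|\le\eps r^n$.
\end{itemize}
A cube $Q$ of the grid $r\mathbb Z^d$, with $r$ a power of two, is \textbf{defective} if $B(q,r)$ is not good for some $q\in V\cap Q$.
\end{Defi}

We write $KQ$ for the concentric dilate of $Q$.

\begin{Prop}\label{good}
Given $\eps$, there are $m$, an odd integer $K$ and $z_0$ such that, for $z\ge z_0$ and $\dist(KQ,\Lambda^c)>10$,
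\[
P_\Lambda^\xi(Q\text{ is defective})\le C_z\,e^{-r^{1/5}}\,P_\Lambda^\xi\big(\dist(V,KQ)\le10\big).
\]
\end{Prop}
\begin{proof}
We prove a deterministic claim: for suitable $m,\delta,K$ and all large $r$, the cube $Q$ is not defective whenever all balls in $KQ$ with integer centre and integer radius at least $\sqrt r$ are $\delta$-tame.

This suffices. If $V$ meets $Q$, a chain of void cells outside $KQ$ joins $\Lambda^c$ to the $10$-neighbourhood of $KQ$. That event depends only on the outside of $KQ$ and implies $\dist(V,KQ)\le10$. We condition on the outside and apply Lemma \ref{tamelemma}.

If the claim is false, there are counterexamples $B(q_j,r_j)$ with $m=j$, $\delta=1/j$, $K=2j+1$ and $r_j$ as large as we wish. We take $r_j^{1/2}\geq j^{2d}$.

\emph{Lower density.} Let $p$ be an integer point within $\sqrt d$ of $V$, with $|p-q_j|=O(r_j)$. Put $M(s)=|V\cap B(p,s)|$, for powers of two $s$ with $\sqrt{r_j}\le s=O(r_j)$. Choose $\rho\in[0.6s,0.7s]$ such that $V$ has volume $e\le CM(s)/s$ in $\{\rho-1\le|y-p|\le\rho+2\}$. Apply the Sobolev--Poincar\'e inequality to $u$ on a well chosen sphere of this shell, and integrate radially. This gives
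\[
\min\Big(\int_Su,\int_S(1-u)\Big)\le C\big(e+e^{n/(n-1)}\big).
\]
The same bound then holds for $|W_1|$, with $W_0=\emptyset$ and one of the two constant $\chi'$. Let $Z$ consist of $W_1$ and of those clusters of cells of $V$ inside $B(p,s)$ that meet $B(p,0.8s)$. These clusters have diameter at least $s/10$, and each component of $W_1$ touches one of them or equals $S$. So \eqref{tame} gives
\[
M(s/2)\le C\big(e+e^{n/(n-1)}\big)+\delta M(s).
\]
For a small $c_0$ and large $j$, the bound $M(s)\le c_0s^n$ therefore implies $M(s/2)\le2^{-3n}M(s)$. If this bound held at a scale of order $r_j$, iteration down to the scale $\sqrt{r_j}$ would give $M=O(r_j^{-n/2})$. That is less than the volume of one cell. Hence $M(s)\ge c_0s^n$ at all scales of order $r_j$.

\emph{The limit.} Rescale space by $r_j$ about $q_j$. The images of the measures $r_j^{-n}\mathbf 1_V\,dy$ are locally bounded. Along a subsequence they converge to a measure $\mathfrak m$, and $u$ converges in $L^1_{\rm loc}$ to an indicator $\mathbf 1_{E_\infty}$, with $|\nabla\mathbf 1_{E_\infty}|\le\mathfrak m$.

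Let $E'$ be a bounded smooth open set. Use the competitor in which $W_0$ consists of the cells within distance $1/2$ of the enlarged copy of $\partial E'$, and $\chi'=-$ exactly inside it. Take $Z=(V\cap O)\cup S\cup W_0$ and average \eqref{tame} over $\rho\in[\rho_1r_j,\rho_2r_j]$. Writing $B_\rho=B(0,\rho)$, we obtain
\[
\mathfrak m(\mathring B_{\rho_1})\le\Per(E',B_{\rho_2})+\frac{C}{\rho_2-\rho_1}\big|(E'\triangle E_\infty)\cap(B_{\rho_2}\setminus B_{\rho_1})\big| .
\]
By smooth approximation \cite[Chapter 13]{Ma}, this extends to all sets of locally finite perimeter. Take $E'=E_\infty$ outside a compact subset of $\mathring B_{\rho_1}$ and let $\rho_2\downarrow\rho_1$. We find that $\mathfrak m=|\nabla\mathbf 1_{E_\infty}|$ and that $E_\infty$ minimizes perimeter under all compactly supported modifications.

Since $d\le7$, such a set is empty, full or a half-space (\cite{Si}; see \cite[Chapter 28]{Ma}). By the lower density bound, every limit point of the rescaled sets $V$ lies in the support of $\mathfrak m$. This includes the origin, so $E_\infty=\{y\cdot\nu<0\}$ for some $\nu$. The first condition for a good ball and the volume bound follow for large $j$. Finally $\mathfrak m+\partial_\nu\mathbf 1_{E_\infty}=0$, so \eqref{ray} gives $\int_{\cS\cap B(q_j,r_j)}|\n-\nu|=o(r_j^n)$. Thus $B(q_j,r_j)$ is good, a contradiction.
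\end{proof}

\begin{Lemm}\label{planes}
Let $B(q,r)$ be good with vector $\nu$, and let $r/100\le s\le r$. For an affine function $\lambda$ with $|\nabla\lambda|=1$ and $\nabla\lambda\cdot\nu\ge0$, put $N(\lambda)^2=s^{-n}\int_{V\cap B(q,s)}\lambda^2$. If $N(\lambda),N(\lambda')\le C\eps r$, then on $B(q,r)$
\[
|\lambda(y)-(y-q)\cdot\nu|\le C'\eps r,\qquad|\lambda-\lambda'|\le C'\big(N(\lambda)+N(\lambda')\big).
\]
\end{Lemm}
\begin{proof}
Apply \eqref{cross} to the lines parallel to $\nu$. It shows that $\lambda$ has quadratic mean $O(\eps r)$ on the disc of radius $s/2$ through $q$ normal to $\nu$. This gives the first bound.

Now take coordinates $(x,t)$ with $\lambda=t$. Then $\lambda'=(1+|\nabla l|^2)^{-1/2}(t-l(x))$ with $l$ affine and $|\nabla l|\le C\eps$. Apply \eqref{cross} to vertical lines. On a disc of radius $s/2$, the quadratic mean of $l$ is at most $C(N(\lambda)+N(\lambda'))$. This gives the second bound.
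\end{proof}

\subsection{Mixing away from the interface}

Let $\Gamma$ be the union of the cells of $\Lambda$ within distance $10$ of $V^*$, and let $D=\Lambda\setminus\Gamma$. Let $\I$ be generated by $V$ and the configuration in $\Gamma$. Then $\chi$ and $\cS$ are $\I$-measurable. The event $\{V=V_0\}$ depends only on the configuration in the corresponding set $\Gamma$. So, given $\I$, the law in $D$ is the finite volume measure with boundary condition $\omega_\Gamma$.

Colouring each point of $D$ by its phase is always admissible. Lemma \ref{surgery} with $W=\emptyset$ therefore gives, for large $z$ and any union of cells $X\subset D$,
\begin{equation}\label{void}
P^\xi_\Lambda(X\text{ is void}\mid\I)\le e^{-z|X|/2}.
\end{equation}
This bound and (P2) also hold in a box whose exterior is filled with one colour. Below, $\|\cdot\|_p$ denotes norms conditional on $\I$.

\begin{Lemm}\label{mix}
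Let $z$ be large.
\begin{itemize}
\item[(i)] If $F,F'$ are centred given $\I$ and depend on the points in $B(x,3)$ and $B(y,3)$ respectively, then $|\E[FF'\mid\I]|\le C_ae^{-|x-y|/2}\|F\|_4\|F'\|_4$.
\item[(ii)] If $\varrho=\varrho(x)\ge200$ and $F$ depends on the points in $B(x,\varrho/2)$, then, with $\mu=\mu^{\chi(x)}$,
\[
|\E[F\mid\I]-\mu(F)|\le C_ae^{-\varrho/10}\big(\|F\|_2+\|F\|_{L^2(\mu)}\big).
\]
\end{itemize}
\end{Lemm}
\begin{proof}
Take two independent samples. For (i), both have the conditional law. For (ii), the second is drawn in a large box surrounded by the colour $\chi(x)$, and this box tends to $\R^d$ at the end.

Call a cell of $D$ \emph{bad} if, in one of the samples, it contains no point of colour $\chi$ (of colour $\chi(x)$ in case (ii)). Let $W$ consist of the cells meeting the ball $B(x,\rho)$ on which $F$ depends, together with the bad cells joined to them by linked chains of bad cells. Exchange the two samples in the cells of $D$ within distance $5$ of $W$. Near the edge of this region, the cells of $D$ have the same colour in both samples. The exchange thus preserves admissibility and $W$, and is a measure preserving involution. In case (ii) we use it only when $W\subset B(x,3\varrho/4+10)$.

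It follows that only the event that $W$ comes within distance $6$ of $B(y,3)$, or leaves $B(x,3\varrho/4)$, contributes to the quantity to be estimated. By H\"older's inequality it remains to show that a bad chain starting near $B(x,\rho)$ travels a distance $s$ with probability at most $C_a(1+\rho)^de^{-s}$.

By (P2), such a chain is covered by hulls from the two samples. Keep the maximal ones. Their bubbles form a linked set of cells, each void in one of the samples, whose convex hull contains the chain. If this set has $k$ cells, then $k\geq cs$ and it lies within distance $Ck$ of the ball. Counting such sets and using \eqref{void} gives the bound for large $z$.
\end{proof}

\subsection{The stress tensor}

For a compactly supported matrix field $T$, define
\[
\sigma_{\partial U}(T)=\int_{\partial U}\int_0^1\langle T(y+s\n)\n,\n\rangle\,ds\,dy,\qquad
\sigma(T)=z\int_U\tr T-\sum_{x\in\omega^+}\tr T(x)-z\,\sigma_{\partial U}(T).
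\]
Define $\sigma_\cS$ in the same way, with $\cS$ in place of $\partial U$. All three depend only on the symmetric part $T^{\rm s}$ of $T$.

Let $Y$ be a smooth vector field with compact support at distance larger than $3$ from $\Lambda^c$, and let $\Phi_t$ be its flow. The ball containing $y\in\partial U$ has centre $y+\n$. Hence
\[
\frac d{dt}\Big|_{t=0}|U(\Phi_t\omega^+)|=-\int_{\partial U}Y(y+\n)\cdot\n\,dy=\int_U\operatorname{div}Y-\sigma_{\partial U}(\nabla Y).
\]
The volume is Lipschitz in the positions of the centres, so a change of variables gives
\begin{equation}\label{ward}
\frac d{dt}\Big|_{t=0}\E[F(\Phi_t\omega^+)]=\E[F(\omega^+)\,\sigma(\nabla Y)].
\end{equation}
This holds for local $F$ growing polynomially in the number of points, and also under $\mu^\pm$. The right side vanishes if $F$ depends only on the points outside the support of $Y$.

Let $T$ be supported in $B(p,1)$, with $|T|\le1$ and $\dist(p,\Lambda^c)>20$. By isotropy, $\mu^\pm(\sigma(T))=\pi^\pm\int\tr T$ for two constants $\pi^\pm$. Lemma \ref{mix}(ii) gives
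\begin{equation}\label{bulk1}
\Big|\E[\sigma(T)\mid\I]-\pi^{\chi(p)}\int\tr T\Big|\le C_ze^{-\varrho(p)/10}\qquad\text{if }\varrho(p)\ge200 .
\end{equation}
If $\tr T=0$, then $\sigma(T)=-z\sigma_{\partial U}(T)$ and $|\sigma_{\partial U}(T)|\le C$. The part $\partial U\setminus\cS$ contributes only if $D$ has a void cell near $p$. Combining \eqref{void} and Lemma \ref{mix}(ii), we get
\begin{equation}\label{bulk2}
\big|\E[\sigma(T)\mid\I]+z\sigma_\cS(T)\big|\le z\,\gamma(z)\,e^{-\varrho(p)/20}\qquad\text{if }\tr T=0,
\end{equation}
where $\gamma(z)\to0$ as $z\to\infty$ for fixed $a$.

Set $\Sigma(Y)=\E[\sigma(\nabla Y)\mid\I]$. Using the regular conditional law, this is defined for all $Y$ simultaneously. The point of the next bound is that it has order $R^n$ and not $R^d$.

\begin{Prop}\label{fisher}
If $R\ge100$, $B(o,10R)\subset\Lambda$ and $Y$ is supported in $B(o,2R)$, then $\E[\Sigma(Y)^2]\le C_zR^n\|\nabla Y\|_\infty^2$.
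\end{Prop}
\begin{proof}
By linearity we may take $Y=ge$, with $e$ a unit vector and $\|\nabla g\|_\infty=1$. By \eqref{area},
\[
J:=\E\int_{B(o,2R+3)}e^{-\varrho(x)/20}dx\le C_aR^n .
\]
Let $k$ be an even mollifier supported in the unit ball, and put $k_x=k(\cdot-x)$. Then $G:=\sigma(\nabla Y)=\int s_x\,dx$, where $s_x=\sigma(k_x\nabla Y)$ depends on the points in $B(x,3)$.

Let $Y_{x,\rho}$ be $Y-Y(x)$ multiplied by a standard cutoff, equal to $1$ on $B(x,\rho)$ and supported in $B(x,2\rho)$. Thus $|\nabla Y_{x,\rho}|\le C$. Put $t_x=s_x\,\sigma(\nabla Y_{x,4})$. We show that $\E G^2$ and $\E\operatorname{Var}(G\mid\I)$ both equal $\E\int t_x\,dx$, up to an error $C_zJ$. Their difference is $\E[\Sigma(Y)^2]$.

\emph{The second moment.} The field $Y-Y_{x,4}$ equals the constant $g(x)e$ on $B(x,4)$, and $\sigma$ is translation covariant. So \eqref{ward} gives
\[
\E[s_xG]=\E t_x+\E\sigma\big(g(x)\partial_e(k_x\nabla Y)\big).
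\]
With $\tilde g=g*k$, integration in $x$ turns the last term into $\E\sigma(\partial_e(\tilde g\nabla Y))$. By \eqref{ward} with $F=1$, we may subtract from its argument the gradient of the field $\tilde g\,\partial_eg\,e$. What remains is
\[
e\otimes(\partial_e\tilde g\,\nabla g-\partial_eg\,\nabla\tilde g),
\]
which is bounded and traceless. By \eqref{ray} and \eqref{bulk2}, it contributes at most $C_zJ$.

\emph{The conditional variance.} We compare $\Cov(s_x,G\mid\I)$ with $\E[t_x\mid\I]$. Given $\I$, the $+$ points in $D$ are dominated by a Poisson process. So Lemma \ref{mix}(i) gives $|\Cov(s_x,s_y\mid\I)|\le C_ze^{-|x-y|/2}$, and in particular $|\Cov(s_x,G\mid\I)|\le C_z$. Given the set of void cells, the number of points in a cell has moments bounded by $C_z$. Hence $\E[|t_x|\mid V]\le C_z$. The points with $\varrho(x)<200$ therefore contribute at most $C_zJ$.

Now let $\varrho(x)\ge200$, $\rho=\varrho(x)/8$ and $\mu=\mu^{\chi(x)}$. Up to errors $C_ze^{-\varrho(x)/20}$,
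\[
\Cov(s_x,G\mid\I)\approx\Cov\big(s_x,\sigma(\nabla Y_{x,\rho})\mid\I\big)\approx\mu\big(s_x\sigma(\nabla Y_{x,\rho})\big)=\mu(t_x)\approx\E[t_x\mid\I].
\]
The first step is Lemma \ref{mix}(i), since $\nabla Y=\nabla Y_{x,\rho}$ on $B(x,\rho)$. The second and last steps are Lemma \ref{mix}(ii), together with $\mu(\sigma(\nabla Y_{x,\rho}))=0$. The equality is \eqref{ward} under $\mu$, since $Y_{x,\rho}-Y_{x,4}$ vanishes on $B(x,4)$.
\end{proof}

We need a version that applies to fields depending on the interface. Let $\zeta$ be a standard cutoff, equal to $1$ on $B(o,R)$ and supported in $B(o,2R)$. Put
\[
w(\mathbf k)=(|\mathbf k|+R^{-1})^5+(|\mathbf k|+R^{-1})^{d+5},\qquad
\N=\sum_{j=1}^d\int_{\R^d}\frac{|\Sigma(\zeta e^{i\mathbf k\cdot y}e_j)|^2}{w(\mathbf k)}\,d\mathbf k .
\]
Proposition \ref{fisher}, Fourier inversion and the Cauchy--Schwarz inequality give
\begin{equation}\label{noise}
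\E\N\le C_zR^n\Upsilon(R),\qquad|\Sigma(\zeta Y)|^2\le C\N\int w|\hat Y|^2\quad\text{for all }Y.
\end{equation}
The last integral is invariant under isometries.

\subsection{Improvement of flatness}

We prove Theorem \ref{t1}. Fix a centre $o$ at distance $\ell$ from $\Lambda^c$, and let $R_0\le R\le\ell/K'$, with $R_0$ and $K'$ large constants. Let $\mathcal B$ be the sum of $r^{d+2}$ over the defective cubes that meet $B(o,R)$ and have side $r\le8R$. Proposition \ref{good} and \eqref{area} give $\E\mathcal B\le C_zR^n$. We show that, almost surely,
\begin{equation}\label{step}
A(o,\theta R)^2\le\theta^3A(o,R)^2+C_z\big(1+R^{-n}(\mathcal B+\N)\big).
\end{equation}

\paragraph{Step 1.} We choose coordinates. Let $r_*$ be a power of two in $[\theta R/(2d),\theta R/d]$. We may assume that $V$ meets $B(o,\theta R)$. We may also assume that no cube counted in $\mathcal B$ has side at least $r_*$, since otherwise \eqref{step} follows from the trivial bound $A(o,\theta R)^2\le CR^3$.

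A point of $V\cap B(o,\theta R)$ is then the centre of a good ball of radius between $4R$ and $8R$. In particular $A(o,R)\le C\eps R$. Take coordinates $(x,t)\in\R^n\times\R$ in which an optimal hyperplane for $A(o,R)$ is $\{t=0\}$ and $o$ lies on the $t$-axis. Let $e$ be the vertical unit vector. By Lemma \ref{planes}, $|t|\le C\eps R$ on $V\cap B(o,3R)$. We orient $t$ so that the phase is $+$ above this slab and $-$ below it. For $|x|\le 2R/3$, define the height
\[
h(x)=\int_{-R/4}^{R/4}\big(\mathbf 1_E(x,t)-\mathbf 1_{t<0}\big)\,dt .
\]

\paragraph{Step 2.} We decompose the hyperplane into cubes. A point is \emph{over} a set $Q\subset\R^n$ if $x\in Q$ and $|t|\le R/4$. Let $\kappa$ be a power of two in $[16d,32d]$. A dyadic cube $Q$ of side $r$ is \emph{low} if $|t|\le\eta r$ on the part of $V$ over $5Q$. It is \emph{regular} if it is low and $B(q,\kappa r)$ is good for every $q\in V$ over $5Q$.

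The cubes of side $r_*$ meeting $\{|x|\le R/2\}$ are regular, by Step 1. Subdivide them, and keep subdividing every regular cube. This ends with a partition $\mathcal Q$ into non-regular cubes, all of whose ancestors are regular. Their sides satisfy $r_Q\ge1/\eps$, because good balls have radius at least $\eps^{-2}$.

Let $Q\in\mathcal Q$ have side $r$ and parent $\hat Q$. Every vertical line over $5\hat Q$ meets $V$ at a height at most $2\eta r$ in absolute value. So the hyperplane of a good ball of $\hat Q$ is the graph of an affine function $l_Q$ with $|\nabla l_Q|\le C\eta$. Its vector $\nu$ points upwards, since the phase is $+$ above. Hence, over $4\hat Q$,
\begin{equation}\label{whit}
\begin{gathered}
|t|\le2\eta r\ \text{ and }\ |t-l_Q|\le C\eps r\ \text{ on }V,\qquad|h-l_Q|\le C\eps r,\\
|V|+\int_\cS1\le Cr^n,\qquad\int_\cS|\n-e|\le C\eta r^n .
\end{gathered}
\end{equation}
Put $\W^2=\sum_{Q\in\mathcal Q}\eta^2r_Q^{n+2}$. If $Q$ is not low, then $|l_Q|\ge\eta r/2$ somewhere on $5Q$. So $\int_Ql_Q^2\ge c\eta^2r^{n+2}$, and by \eqref{cross} the integral of $t^2$ on the part of $V$ over $Q$ is at least $c\eta^2r^{n+2}$. If $Q$ is low, it is associated with a defective cube of side $\kappa r$, and each defective cube is used a bounded number of times. Thus
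\begin{equation}\label{Wbound}
\W^2\le CR^nA(o,R)^2+C\mathcal B .
\end{equation}

For $x\in Q$ and any $x'$ in the domain of $h$, we have $|h(x)-h(x')|\le C\eta|x-x'|+C\eps r_Q$. This follows from \eqref{whit} if $x'\in4\hat Q$. Otherwise use a low ancestor of side comparable to $|x-x'|$, or Step 1 if $|x-x'|\geq r_*$. Let $f$ be the function $\inf_{x'}(h(x')+C\eta|\cdot-x'|)$, mollified at scale one. On each $Q\in\mathcal Q$,
\[
|\nabla f|\le C\eta,\qquad|f-h|\le C\eps r_Q,\qquad|f|\le C\eta r_Q .
\]
Hence $\|f-h\|_{L^2}\le C\eta\W$, and $\|f\|_{H^d}\le C\W$ on $\{|x|\le R/4\}$.

\paragraph{Step 3.} We build a test function. Let $\psi$ be a fixed smooth radial kernel, rescaled so that it is supported in $\{|x|\le R/16\}$, with $\int\psi=1$ and $\int|x|^2\psi=0$. By Newton's theorem, $\delta_0-\psi=\Delta\mathcal K$ for a function $\mathcal K$ supported in the same ball. The moment condition gives $\int\mathcal K=0$.

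Let $\zeta_1$ be a standard cutoff, equal to $1$ for $|x|\le R/16$ and to $0$ for $|x|\geq R/8$. Put
\[
\varphi=\zeta_1^2(f-\psi*f),\qquad g=\mathcal K*\varphi,\qquad\mathcal D^2=\int\zeta_1^2(f-\psi*f)^2 .
\]
Then $g$ is supported in $\{|x|\le R/4\}$, $\int g=0$ and $\Delta g=\varphi-\psi*\varphi$. Consequently
\[
\int f\Delta g=\mathcal D^2,\qquad|\nabla\Delta g|\le C\eta,\qquad\|\nabla^2g\|_{H^d}\le C\W .
\]
Let $\mathcal M$ be the Hardy--Littlewood maximal function of $|\nabla^2g|$, and put $b_Q=\inf_Q\mathcal M+\eta r_Q$. The interior estimate for Poisson's equation bounds $|\nabla^2g|$ on a ball of radius $\rho$ by a constant times its mean on the double ball, plus $C\rho\|\nabla\Delta g\|_\infty$. With the maximal inequality in $L^2$, this gives
\begin{equation}\label{bQ}
|\nabla^2g|\le C\lambda b_Q\ \text{ on }\lambda Q\quad(\lambda\ge1),\qquad\sum_Q|Q|\,\eta r_Q\,b_Q\le C\W^2 .
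\end{equation}

\paragraph{Step 4.} We extend $g$ to a vector field. Let $v$ be uniform in the ball of $\R^n$ of radius $\sqrt{n+2}$, so that it is centred with identity covariance. Denote averages over $v$ by brackets, and set
\[
Y(x,t)=\big\langle g(x-tv)\,(v,1)\big\rangle .
\]
Each field in this average is constant in its own direction, so $\operatorname{div}Y=0$. We have
\[
\nabla Y=\big\langle(v,1)\otimes(\nabla g,-v\cdot\nabla g)(x-tv)\big\rangle .
\]
If $\nabla g(x-tv)$ is replaced by $\nabla g(x)$, this matrix becomes antisymmetric. Therefore
\begin{equation}\label{sym}
|(\nabla Y)^{\rm s}(x,t)|\le C|t|\sup_{|x'-x|\le C|t|}|\nabla^2g(x')| .
\end{equation}
If $\phi$ is the density of $v$, then $y\phi(y)=-\nabla\tilde\phi(y)$ for a compactly supported probability density $\tilde\phi$. An integration by parts gives
\begin{equation}\label{vert}
\partial_tY_d(x,t)=t\int\tilde\phi(y)\Delta g(x-ty)\,dy=t\,\Delta g(x)+O(\eta t^2).
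\end{equation}
Finally, write $\mathbf k=(k,k_d)$. Then $|\hat Y(\mathbf k)|\le C|\hat g(k)|\,|k|^{-1}\mathbf 1_{|k_d|\le C|k|}$. Separating $|k|\ge1/R$ from $|k|<1/R$, and using Poincar\'e's inequality for $g$, we get
\begin{equation}\label{norm}
\int w|\hat Y|^2\le C\|\nabla^2g\|_{H^d}^2+CR^{-4-n}\|g\|_{L^1}^2\le C\W^2 .
\end{equation}

\paragraph{Step 5.} We evaluate $\Sigma(\zeta Y)$. The support of $Y$ lies in $\{|x|\le R/4+C|t|\}$. So $Y\otimes\nabla\zeta$ is supported at distance at least $cR$ from $V$. Its trace is $\operatorname{div}(\zeta Y)$, whose integrals over $\{t>0\}$ and $\{t<0\}$ are $\mp\int g=0$. All our functions are bounded by a power of $R$. By \eqref{bulk1} and a partition of unity, this part of $\nabla(\zeta Y)$ contributes at most $C_z$.

The other part, $\zeta\nabla Y$, is traceless, and we apply \eqref{bulk2} to its symmetric part. On the support of $\zeta$,
\[
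e^{-\varrho(p)/20}\le C_a\int_Ve^{-|p-q|/20}\,dq+e^{-cR}.
\]
For $q\in V$ over $Q$, the bounds \eqref{bQ} and \eqref{sym} give $|(\nabla Y)^{\rm s}|\le C(1+s)^2\eta r_Qb_Q$ on $B(q,s)$. The other points of $V$ are at distance at least $cR$ from the support of $\zeta Y$. Taking $z$ so large that $C_a\gamma(z)\le\eta$, we obtain
\[
\big|\Sigma(\zeta Y)+z\sigma_\cS(\zeta\nabla Y)\big|\le Cz\eta\W^2+C_z .
\]

Now let $y=(x,t)\in\cS$ be over $Q$, and let $0\le s\le1$. We use $\n\otimes\n=\n_d\,e\otimes e+O(|\n-e|)$, together with \eqref{sym}, \eqref{vert} and $1\le\eps r_Q$. This gives
\[
\langle\nabla Y(y+s\n)\n,\n\rangle=t\,\Delta g(x)\,\n_d+O\big(\eta r_Qb_Q(\eta+|\n-e|)\big).
\]
By \eqref{whit} and \eqref{bQ}, the error integrates to $O(\eta\W^2)$. The divergence theorem in $E$ gives $\int_\cS t\,\Delta g(x)\,\n_d=\int h\Delta g$, and this equals $\mathcal D^2+O(\eta\W^2)$ by Steps 2 and 3. With \eqref{noise} and \eqref{norm} we conclude that
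\begin{equation}\label{Dbound}
\mathcal D^2\le C\eta\W^2+C\N^{1/2}\W+C_z\le C\eta\W^2+C_z(1+\N).
\end{equation}

\paragraph{Step 6.} We find a better hyperplane. Let $l$ be the first order Taylor polynomial of $\psi*f$ at the origin. Since $|\nabla^2(\psi*f)|\le CR^{-2-n/2}\W$ for $|x|\le R/16$,
\[
\int_{|x|\le4\theta R}(f-l)^2\le2\mathcal D^2+C\theta^{n+4}\W^2 .
\]
The cubes of $\mathcal Q$ over which $B(o,\theta R)$ lies are contained in $\{|x|\le4\theta R\}$. On each of them, the supremum of the affine function $l_Q-l$ is comparable to its quadratic mean. So \eqref{whit} gives
\[
(\theta R)^nA(o,\theta R)^2\le\int_{V\cap B(o,\theta R)}(t-l(x))^2\le C\int_{|x|\le4\theta R}(f-l)^2+C\eta^2\W^2 .
\]
Insert \eqref{Dbound} and \eqref{Wbound}, and recall that $\eta=\theta^{n+4}$. We obtain \eqref{step} with $C\theta^4$ in place of $\theta^3$, where $C$ depends only on $d$. We choose $\theta\le1/C$.

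\paragraph{Conclusion.} Taking expectations in \eqref{step} gives
\[
\E A(o,\theta R)^2\le\theta^3\,\E A(o,R)^2+C_z\Upsilon(R)\qquad(R_0\le R\le\ell/K').
\]
By \eqref{area}, $\E A(o,R)^2\le C_zR^2$ for all $2\le R\le\ell/4$. This covers the radii $R\le R_0$ and those comparable to $\ell$. Iterating from the latter proves Theorem \ref{t1}.

\subsection{Passage to infinite volume}\label{last}

We prove Theorem \ref{t2}. Let $P$ be an extremal Gibbs measure. Its conditional laws in the boxes $[-L,L]^d$ satisfy the previous estimates. As $L\to\infty$, the interfaces of these boxes converge, on each bounded set, to the union $V$ of the infinite clusters of void cells. The event $\{V\neq\emptyset\}$ is a tail event.

If $V=\emptyset$ almost surely, then $\varrho(0)\to\infty$ as $L\to\infty$. By Lemma \ref{mix}(ii), $P$ is a mixture of $\mu^+$ and $\mu^-$, hence one of them.

Suppose now that $V\ne\emptyset$ almost surely. The phases then converge as well. By Fatou's lemma, $P(A(x,r)^2)\le C_z$ for all $x$ and $r\geq2$, and a cube of side $r$ is defective with probability at most $C_ze^{-r^{1/5}}$. Below, $r$ and $s$ are powers of two.

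Assume that $\dist(x,V)\le r/4$ and that the nearest point of $V$ is the centre of a good ball of radius $4r$. Let $\lambda_{x,r}$ be the signed distance to an optimal hyperplane for $A(x,r)$, positive on the $+$ side. Lemma \ref{planes} and \eqref{cross} give
\begin{equation}\label{signed}
\big|\lambda_{x,r}(x)-\chi(x)\dist(x,V)\big|\le C\eps r .
\end{equation}
If the same assumptions hold at scale $2r$, they also give
\begin{equation}\label{chain}
|\lambda_{x,r}-\lambda_{x,2r}|\le C\big(A(x,r)+A(x,2r)\big)\quad\text{on }B(x,r).
\end{equation}

Take first $x=0$. By the Borel--Cantelli lemma, the assumptions hold for all large $r$. Since $\sum_sA(0,s)/s<\infty$ almost surely, \eqref{chain} shows that $\nabla\lambda_{0,r}$ converges to a random unit vector $\nu$. Summing \eqref{chain} gives, for large $r$ and $y\in B(0,r)$,
\[
|\lambda_{0,r}(y)-y\cdot\nu|\le C(\omega)+C\sum_s\min(1,r/s)\,A(0,s),
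\]
where $C(\omega)$ is almost surely finite. The sum has expectation at most $C_z\log r$.

Now let $|x|\to\infty$. Choose $r_2\in[8|x|,16|x|]$, and let $r_1$ be the least power of two above both $4\dist(x,V)$ and $\log|x|$. With probability tending to one, the assumptions hold at $x$ for all $r\in[r_1,r_2]$. Lemma \ref{planes} then also gives
\[
|\lambda_{x,r_2}(x)-\lambda_{0,r_2}(x)|\le C\big(A(x,r_2)+A(0,r_2)\big).
\]
Sum \eqref{chain} from $r_1$ to $r_2$, and use \eqref{signed} at scale $r_1\le8\dist(x,V)+2\log|x|$. We find
\[
\big|\chi(x)\dist(x,V)-x\cdot\nu\big|\le\tfrac12\dist(x,V)+\Xi_x\log|x| ,
\]
where the variables $\Xi_x$ are bounded in probability.

In particular, for fixed $y$, $\chi(jy)$ converges in probability to the sign of $y\cdot\nu$ on $\{y\cdot\nu\neq0\}$ as $j\to\infty$. Changing the configuration in a bounded set changes $V$ and $\chi$ only in a bounded set. So $\nu$ is tail measurable, hence constant.

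Finally, when $x\cdot\nu/\log(2+|x|)\to\pm\infty$, the last estimate shows that $\chi(x)\dist(x,V)\to\pm\infty$ in probability. Lemma \ref{mix}(ii), with $L\to\infty$, gives $P(F\circ\tau_x)\to\mu^\pm(F)$. This proves Theorem \ref{t2}.

\end{document}
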